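\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[margin=1.1in]{geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\B}{\mathbb B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cA}{\mathcal A}
\newcommand{\cW}{\mathcal W}
\newcommand{\eps}{\varepsilon}
\newcommand{\les}{\lesssim}

\begin{document}

\begin{abstract}
We prove that the two dimensional cubic Dirac equation, with the charge conserving nonlinearity that governs wave packets in honeycomb lattices, forms singularities in finite time.  When the self-interaction of each spinor component is stronger than the cross-interaction, we construct infinitely many smooth self-similar solutions of the massless equation.  They yield blow-up from $C_c^\infty$ data, and blow-up persists after adding a mass or any smooth potential.  For the remaining honeycomb couplings, and for the nonlinearity $|\psi|^2\psi$, we obtain blow-up from compactly supported $C^k$ data for every $k$.  We also show that the Lorentz invariant equation, which lies at an endpoint of our range, has no self-similar solutions of this type.
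\end{abstract}

\title[Blow-up for the Cubic Dirac Equation]{The Cubic Dirac Equation in Two Dimensions: Self-Similar Solutions and Finite Time Blow-up}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

The subject of this paper is the cubic Dirac equation
\begin{equation}\label{eq:NLD}
i\partial_t\psi=(D_0+V(x))\psi-N(\psi)\psi
\end{equation}
for a spinor $\psi(t,x)\in\C^2$, $x\in\R^2$.  The massless Dirac operator is $D_0=-i\alpha\cdot\nabla$, and we fix the matrices
$$
\alpha_1=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad
\alpha_2=\begin{pmatrix}0&-i\\i&0\end{pmatrix},\qquad
\beta=\begin{pmatrix}1&0\\0&-1\end{pmatrix}.
$$
The potential $V$ is a Hermitian matrix whose entries are smooth and bounded together with all their derivatives.  The choice $V=m\beta$ gives the massive operator $D_m$.  The nonlinearity is
\begin{equation}\label{eq:N}
N(\psi)=\begin{pmatrix}g_1|\psi_1|^2+g_2|\psi_2|^2&0\\0&g_1|\psi_2|^2+g_2|\psi_1|^2\end{pmatrix},
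\qquad g_1,g_2\in\R,\quad g_1\neq0 .
\end{equation}

Equation \eqref{eq:NLD} describes nonlinear waves near the Dirac points of graphene and of its optical and atomic analogues.  Fefferman and Weinstein \cite{FW} derived it from the nonlinear Schr\"odinger equation with a honeycomb potential, and Arbunich and Sparber \cite{AS} justified the derivation.  In that setting $0<g_2/g_1\leq2$.  In the tight-binding limit $g_2=0$, see \cite{ANZ,HC}.  The case $g_2=g_1$ is the nonlinearity $|\psi|^2\psi$, and $g_2=-g_1$ is the Lorentz invariant Soler model.

The equation is Hamiltonian and conserves the charge $\|\psi\|_2^2$, but its energy is unbounded above and below.  When $V=0$ it is invariant under $\psi\mapsto\lambda^{\frac12}\psi(\lambda t,\lambda x)$, so the charge is too weak to control solutions.  For data in $H^k(\R^2)$, $k\geq2$, the standard contraction argument gives a unique maximal solution.  It continues as long as it stays bounded, it inherits any further Sobolev regularity of the data, and it propagates with speed at most one.  We say that it \emph{blows up} if its forward lifespan is finite.

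For the linear equation, Erdo\u gan, Goldberg and Green \cite{EGG} showed that the evolution of $D_0+V$ decays like $t^{-\frac12}$ for suitably localized $V$, apart from a finite rank term caused by zero energy resonances.  The basic nonlinear question is whether dispersion also prevails when the potential is created by a large solution.  We show that it does not.

Below, $A\les B$ means $A\leq CB$ with a constant independent of the relevant parameters, and $A\approx B$ means $A\les B\les A$.  Our main result is the following.

\begin{theorem}\label{thm:main}
Assume that $V=0$ and $|g_2|<|g_1|$.
\begin{enumerate}[i)]
\item There are $\omega\in\R$ and a nonzero $\Psi\in C^\infty(\R^2)$ such that
\begin{equation}\label{eq:ss}
\psi_*(t,x)=|t|^{-\frac12-i\omega}\,\Psi\big(x/|t|\big)
\end{equation}
solves \eqref{eq:NLD} for $t<0$.  It extends smoothly to $t=0$, $x\neq0$, and $|\psi_*(0,x)|=c|x|^{-\frac12}$ with $c>0$.  There is such a solution for every sufficiently large angular momentum.
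\item There are $T>0$ and $\psi_0\in C_c^\infty(\R^2)$ such that the solution with $\psi(-T)=\psi_0$ is smooth on $([-T,0]\times\R^2)\setminus\{(0,0)\}$ and equals $\psi_*$ for $|x|\leq\frac34$.  In particular, as $t\uparrow0$,
$$
\|\psi(t)\|_\infty\approx|t|^{-\frac12},\qquad \|\psi(t)\|_4^4\approx\log\frac1{|t|}.
$$
\end{enumerate}
\end{theorem}

By scaling, the data can be chosen with arbitrarily small charge, or with arbitrarily small supremum norm.  Neither a mass nor an external potential removes the singularity.

\begin{theorem}\label{thm:pot}
Assume that $|g_2|<|g_1|$.  For every potential $V$ as above, there is a solution of \eqref{eq:NLD} with data in $C_c^\infty(\R^2)$ that blows up.
\end{theorem}

The proof also shows that the solutions \eqref{eq:ss} are stable with finite codimension in the backward light cone, see Proposition~\ref{prop:stab}.  For the remaining honeycomb couplings we obtain any finite amount of regularity.

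\begin{theorem}\label{thm:Ck}
Assume that $V=0$ and $g_2/g_1\geq1$, and let $k\geq2$ be an integer.  Then the conclusions of Theorem~\ref{thm:main} hold with $C^k$ in place of $C^\infty$.
\end{theorem}

Thus the large data problem is not globally well-posed in any of the spaces $H^k$, $k\geq 2$, for any honeycomb lattice.  Theorem~\ref{thm:pot} also has a consequence in three dimensions, where $D_m$ and $\beta$ denote the usual $4\times4$ operator and matrix.

\begin{corollary}\label{cor:3d}
If $m\geq0$ and $c_0c_1>0$, then the equation
$$
i\partial_t\psi=D_m\psi-\big(c_0|\psi|^2+c_1(\psi^*\beta\psi)\beta\big)\psi
$$
has a solution with data in $C_c^\infty(\R^3;\C^4)$ that blows up.
\end{corollary}

The ratio $c_0/c_1$ may be arbitrarily small, so the Soler model is a limit of equations with blow-up.  We do not decide whether the Soler model itself blows up.  In fact, Proposition~\ref{prop:soler} shows that Theorem~\ref{thm:main} fails, within our symmetry class, when $g_2=-g_1$.  We also do not know whether $k=\infty$ is possible in Theorem~\ref{thm:Ck}.

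We know of no earlier example of blow-up for a Dirac equation with a local, charge conserving nonlinearity.  Small data theory goes back to Escobedo and Vega \cite{EV}.  For the two dimensional Soler model it was carried to the critical space by Bejenaru and Herr \cite{BH} and by Bournaveas and Candy \cite{BC}.  Special classes of large global solutions are constructed in \cite{CH,CHN}.  In one dimension the Thirring model is globally well-posed \cite{Can}, and Huh and Pelinovsky \cite{HP} excluded self-similar blow-up for a class of cubic equations.  Blow-up is known for nonlinearities that do not conserve the charge \cite{DO}, and for the nonlocal boson star equation \cite{FL}, where the kinetic energy is positive and a virial argument applies.  Equation \eqref{eq:NLD} also has stationary solutions that decay like $|x|^{-1}$, see \cite{Bor}, as do the p-wave resonances of \cite{EGG}.  Our singularities do not come from the concentration of these states.

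As for wave maps \cite{Sh} and compressible fluids \cite{MRRS,BCG}, the main difficulty is that the profile must be regular both at the origin and across a characteristic cone.  Three observations make this tractable.  First, the energy is scale invariant, which gives the profile equation a first integral.  Second, the zero set of this integral contains a simple region with two disjoint exits, and every orbit that stays in the region is regular at the origin.  This allows a shooting argument of Wa\.zewski type, see \cite[Chapter~X]{Har}.  Third, when the angular momentum is large, the equation near the light cone has a scaling limit with an explicit analytic solution.  The analytic solutions on the two sides of it lead to the two different exits.  No numerical computation is used.  The passage from a smooth profile to Theorem~\ref{thm:pot} follows the approach to stability in similarity variables developed in \cite{Don,MRRS}.

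In Section~\ref{sec:red} we reduce the problem to a real system of ordinary differential equations.  Section~\ref{sec:trap} studies this system inside the light cone.  Sections~\ref{sec:smooth} and \ref{sec:finite} treat the neighborhood of the cone, for $|g_2|<|g_1|$ and for $g_2/g_1\geq1$ respectively.  Theorems~\ref{thm:main} and \ref{thm:Ck} are proved in Section~\ref{sec:free}, and Theorem~\ref{thm:pot} in Section~\ref{sec:pot}.  Section~\ref{sec:soler} concerns the Soler model.

\section{The self-similar reduction}\label{sec:red}

The substitution $\psi\mapsto\alpha_1\overline\psi$ changes the sign of $(g_1,g_2)$ and replaces $V$ by $-\alpha_1\overline V\alpha_1$.  Multiplying $\psi$ by a constant multiplies $(g_1,g_2)$ by a positive number.  Hence, when $g_2/g_1>-1$, we may assume that $g_1+g_2=2$, so that
$$
N(\psi)=|\psi|^2+\eps(\psi^*\beta\psi)\beta,\qquad \eps=\frac{g_1-g_2}{g_1+g_2}>-1 .
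$$
Theorem~\ref{thm:main} is the case $\eps>0$, and Theorem~\ref{thm:Ck} is the case $-1<\eps\leq0$.  Until Section~\ref{sec:pot} we take $V=0$, and constants may depend on $\eps$.

Fix an integer $\ell\geq1$, the angular momentum, and put $\kappa=\ell+\frac12$.  In polar coordinates, let
\begin{equation}\label{eq:ansatz}
\psi=\frac1{2\sqrt r}\begin{pmatrix}(u_++u_-)e^{i\ell\theta}\\(u_+-u_-)e^{i(\ell+1)\theta}\end{pmatrix},\qquad u_\pm=u_\pm(t,r).
\end{equation}
Then $|\psi|^2=n/r$ and $\psi^*\beta\psi=S/r$, where $n=\frac12(|u_+|^2+|u_-|^2)$ and $S=\operatorname{Re}(u_+\overline{u_-})$.  Since $\partial_1\pm i\partial_2=e^{\pm i\theta}(\partial_r\pm\frac ir\partial_\theta)$, equation \eqref{eq:NLD} becomes
$$
r(\partial_t\pm\partial_r)u_\pm=(\pm\kappa+i\eps S)u_\mp+inu_\pm .
$$
For $\omega>0$ we look for solutions of the form
\begin{equation}\label{eq:pqdef}
u_+=(r-t)^{-i\omega}p(s),\qquad u_-=(r-t)^{-i\omega}q(s),\qquad s=\frac{t+r}{t-r}.
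\end{equation}
The corresponding $\psi$ has the form \eqref{eq:ss}.  For $t<0$, the value $s=1$ is the axis $r=0$ and $s=0$ is the backward light cone.  The plane $t=0$ is $s=-1$.  Using $1-s=2r/(r-t)$, we obtain
\begin{equation}\label{eq:pq}
\begin{aligned}
(1-s)p'&=-(\kappa+i\eps S)q-inp,\\
s(1-s)q'&=(-\kappa+i\eps S)p+i\big(n-\omega(1-s)\big)q .
\end{aligned}
\end{equation}

We remove the common phase of $p$ and $q$ by setting
$$
a=|p|^2,\qquad b=|q|^2,\qquad S+iJ=p\overline q,\qquad n=\tfrac12(a+b),
$$
and we abbreviate
\begin{equation}\label{eq:abbr}
\begin{aligned}
\Pi&=\kappa+\eps J,&\qquad \mu&=a+sb,\\
Y&=\eps\mu+(1+s)n-\omega(1-s),&\qquad B&=\eps b+n+\omega .
\end{aligned}
\end{equation}
A dot denotes $s(1-s)\frac d{ds}$.  By \eqref{eq:pq}, the quantity $p\overline q$ has derivative $-(\kappa+i\eps S)\mu-i(Y-\eps\mu)p\overline q$.  This leads to the real system
\begin{equation}\label{eq:sys}
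\dot a=-2sS\Pi,\qquad \dot b=-2S\Pi,\qquad \dot S=-\Pi\mu+JY,\qquad \dot J=-SY .
\end{equation}
It is autonomous if one adds the equation $\dot s=s(1-s)$.  We record the consequences
\begin{equation}\label{eq:Ydot}
\dot Y=s(1-s)B-\big(4\eps s+(1+s)^2\big)S\Pi,\qquad (a-sb)'=-b .
\end{equation}

\begin{lemma}\label{lem:integrals}
The quantities $ab-S^2-J^2$ and
$$
E=2\kappa J-\eps S^2-n^2+\omega(b-a)
$$
are constant along solutions of \eqref{eq:sys}.
\end{lemma}

\begin{proof}
Both $ab$ and $S^2+J^2$ have derivative $-2S\Pi\mu$.  The derivatives of $2\kappa J-\eps S^2$, of $-n^2$ and of $\omega(b-a)$ are
$$
-2S\Pi(Y-\eps\mu),\qquad 2S\Pi(1+s)n,\qquad -2S\Pi\omega(1-s).
$$
Their sum is zero by \eqref{eq:abbr}.
\end{proof}

We work on the surface
$$
\Sigma=\{(a,b,S,J):\ a,b\geq0,\ ab=S^2+J^2,\ E=0\}.
$$
On $\Sigma$ we have $S^2+J^2\leq n^2$.  Therefore $\min(1,1+\eps)n^2\leq2(\kappa+\omega)n$, and $\Sigma$ is compact.  Eliminating $S$ from $E=0$ gives
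\begin{equation}\label{eq:Jab}
\eps J^2+2\kappa J=\eps ab+n^2-\omega(b-a).
\end{equation}

The next lemma recovers the spinor from a solution of \eqref{eq:sys}.

\begin{lemma}\label{lem:recon}
Let $2\leq k\leq\infty$ and $\delta>0$.  Suppose that $(a,b,S,J)$ is a $C^k$ solution of \eqref{eq:sys} on $(-\delta,1)$ with values in $\Sigma$.  Assume that $b>0$, that $n=O(1-s)$ as $s\to1$, and that
\begin{equation}\label{eq:compat}
\eps S^2-\kappa J+(n-\omega)b=0\quad\text{at }s=0 .
\end{equation}
Then \eqref{eq:NLD} has a solution \eqref{eq:ss} of the form \eqref{eq:ansatz} with $0\neq\Psi\in C^k(\R^2)$.  It is smooth on $\{t\leq0,\ |x|\neq|t|\}$, it satisfies $|\psi_*|\les|x|^{-\frac12}$, and $|\psi_*(0,x)|=c|x|^{-\frac12}$ with $c>0$.
\end{lemma}

\begin{proof}
Define $\vartheta$ by $\vartheta(0)=0$ and
$$
\dot\vartheta=\frac{\eps S^2-\kappa J}b+n-\omega(1-s).
$$
The right side is $C^k$ and vanishes at $s=0$, so $\vartheta\in C^k$.  Put $q=\sqrt b\,e^{i\vartheta}$ and $p=(S+iJ)q/b$.  Since
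$$
(-\kappa+i\eps S)(S+iJ)=-S\Pi+i(\eps S^2-\kappa J),
$$
the second equation in \eqref{eq:pq} holds.  The first then follows from the equation for $p\overline q=S+iJ$.  The system \eqref{eq:pq} is regular for $s<0$, and $\Sigma$ is compact.  So $(p,q)$ extends to all $s<0$, and it does not vanish there by uniqueness.  Now \eqref{eq:ansatz} and \eqref{eq:pqdef} define a solution with the stated properties in $r>0$, and $c^2=n(-1)$.

It remains to consider the axis.  The profile $\Psi=\psi_*(-1,\cdot)$ is bounded near the origin, because $n=O(1-s)=O(r)$.  For $y\neq0$ it solves
\begin{equation}\label{eq:profile}
(y+\alpha)\cdot\nabla\Psi+(\tfrac12+i\omega)\Psi=iN(\Psi)\Psi .
\end{equation}
There are cut-offs that vanish near the origin, tend to $1$, and have gradients tending to $0$ in $L^1$.  Hence \eqref{eq:profile} holds across the origin in the sense of distributions.  The principal symbol has determinant $(y\cdot\xi)^2-|\xi|^2$, so the system is elliptic for $|y|<1$.  Elliptic regularity gives $\Psi\in W^{1,p}_{loc}$ there for all $p<\infty$, and iteration gives $\Psi\in C^\infty$.
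\end{proof}

\section{Solutions inside the light cone}\label{sec:trap}

Consider the region
$$
\Omega=\{(a,b,S,J)\in\Sigma:\ b<2\omega,\ S>0,\ \Pi>0,\ J<0\}.
$$
While a solution is in $\Omega$, both $a$ and $b$ decrease.  On the closure of $\Omega$ we have
\begin{equation}\label{eq:basic}
\omega(b-a)=n^2+\eps S^2-2\kappa J\geq\min(1,1+\eps)n^2,\qquad 0\leq B\leq(3+2|\eps|)\omega,
\end{equation}
and $B>0$ whenever $b<2\omega$.  For the lower bounds on $B$, note that $B\geq\omega-\frac b2$.

\begin{prop}\label{prop:trap}
There is $\kappa_0=\kappa_0(\eps)$ such that the following holds for $\kappa\geq\kappa_0$ and $\omega>0$.  A solution of \eqref{eq:sys} that lies in $\Omega$ at some $s_0\in(0,1)$ is of exactly one of three types.
\begin{enumerate}[I.]
\item It first leaves $\Omega$ at some $s_1<1$.  There $J<0$, and one of $S,\Pi$ vanishes with negative derivative.
\item It first leaves $\Omega$ at some $s_1<1$.  There $S,\Pi>0$, $J=0$ and $\dot J>0$.
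\item It stays in $\Omega$ on $[s_0,1)$, and $n=O(1-s)$ as $s\to1$.
\end{enumerate}
A continuous path of data $(s_0,\omega,(a,b,S,J)(s_0))$, with $(a,b,S,J)(s_0)\in\Omega$, that contains data of types I and II also contains data of type III.
\end{prop}

\begin{proof}
Suppose that the solution first leaves $\Omega$ at $s_1<1$.  At that point $b<2\omega$.  Also $n>0$, since zero is a solution of \eqref{eq:sys}.

Assume first that $J(s_1)<0$.  If $S(s_1)=0$, then $\dot S(s_1)\leq0$.  Moreover $\dot a=\dot b=\dot J=0$ at $s_1$, so
$$
\ddot S=s(1-s)(JB-\Pi b)<0 .
$$
If $\dot S(s_1)$ were zero, $S$ would be negative just before $s_1$.  Hence $\dot S(s_1)<0$.  If $S(s_1)>0$, then $\Pi(s_1)=0$, which forces $\eps>0$.  We have $\dot\Pi=-\eps SY\leq0$ at $s_1$.  If $Y(s_1)=0$, then \eqref{eq:Ydot} gives $\ddot\Pi=-\eps Ss(1-s)B<0$, and this is impossible for the same reason.  So the solution is of type I.

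Assume next that $J(s_1)=0$.  At $s_1$ we then have $\Pi=\kappa$ and $S^2=ab$, and $b>a$ by \eqref{eq:basic}.  Put $\varrho=a/b$.  Since $\omega>b/2$, the identity in \eqref{eq:basic} gives
$$
\tfrac12(1-\varrho)\leq\tfrac14(1+\varrho)^2+\eps\varrho,\qquad\text{so that}\qquad \varrho\geq(5+4\eps)^{-1}.
$$
Thus $S\approx n>0$.  We know that $\dot J=-SY\geq0$.  Suppose that $Y=0$.  Then $\omega(1-s)\les n$ by \eqref{eq:abbr}, and hence $s(1-s)B\les S$.  Since $4\eps s+(1+s)^2\geq\min(1,1+\eps)$, we obtain from \eqref{eq:Ydot} that
$$
\dot Y\leq CS-\min(1,1+\eps)\kappa S<0
$$
for $\kappa\geq\kappa_0$.  Then $\dot J=0$ and $\ddot J=-S\dot Y>0$, so $J>0$ just before $s_1$, a contradiction.  The solution is of type II.  We note that this paragraph also applies to orbits of the autonomous system in the invariant set $s=0$.

Now suppose that the solution stays in $\Omega$.  Then $a$ and $b$ converge as $s\to1$.  The left side of \eqref{eq:Jab} is strictly increasing in $J$ where $\Pi\geq0$.  So $J$ converges, and so does $S=(ab-J^2)^{\frac12}$.  The limit must be an equilibrium of \eqref{eq:sys} at $s=1$, where $\mu=2n$ and $Y=2(1+\eps)n$.  If $n>0$ in the limit, then $\dot S=0$ gives $\Pi=(1+\eps)J$.  As $\Pi\geq0\geq J$, both vanish, which contradicts $\Pi=\kappa+\eps J$.  Therefore $n\to0$.

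By \eqref{eq:Ydot} we now have $a-sb=\int_s^1b\geq0$, so $0\leq b-a\leq(1-s)b$.  From \eqref{eq:basic} we get $2\kappa|J|\leq\omega(b-a)=o(n)$.  It follows that $S=(1+o(1))n$, and
$$
\dot n=-(1+s)S\Pi=-(2\kappa+o(1))n .
$$
Since $2\kappa>1$, this gives $n=O(1-s)$.

Finally, the exits in types I and II are transversal, so each of these types is an open condition on the data.  The last claim follows from the connectedness of the path.
\end{proof}

\section{Solutions near the light cone when $\eps>0$}\label{sec:smooth}

In this section we prove the following.

\begin{prop}\label{prop:smooth}
Let $\eps>0$.  For every sufficiently large $\kappa$, there are $\omega>0$ and a solution of \eqref{eq:sys} that satisfies the hypotheses of Lemma~\ref{lem:recon} with $k=\infty$.
\end{prop}

A solution that is smooth at $s=0$ must start at an equilibrium.  We use equilibria with $\Pi=Y=0$ and $S=\sigma>0$.  Such a point lies on $\Sigma$ precisely when
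\begin{equation}\label{eq:equil}
J=-\frac\kappa\eps,\quad \omega=\eps a+n,\quad ab=\sigma^2+\frac{\kappa^2}{\eps^2},\quad (a+b)(b-3a)=4\eps a^2+\frac{4\kappa^2}\eps .
\end{equation}
At these points $b<2\omega$.  Also $\eps S^2-\kappa J=\eps ab$, so \eqref{eq:compat} holds.

Put $h=1/\kappa$ and $\varrho=a/b$.  The last two equations in \eqref{eq:equil} give
$$
(1+\eps^2h^2\sigma^2)\big(1-2\varrho-(3+4\eps)\varrho^2\big)=4\eps\varrho .
$$
When $h=0$ this reads $(1+\varrho)(1-(3+4\eps)\varrho)=0$.  It has the simple root $\varrho=\gamma^2$, where
\begin{equation}\label{eq:gamma}
\gamma=(3+4\eps)^{-\frac12},\qquad \eps\gamma^2<\tfrac14 .
\end{equation}
Write $\hat a=ha$, $\hat b=hb$, $\hat\omega=h\omega$ and $\hat B=hB$.  For $\sigma$ in a bounded interval and $h$ small, we obtain a solution of \eqref{eq:equil} for which $\hat a,\hat b,\hat\omega$ are smooth positive functions of $(\sigma,h)$.  At $h=0$ they do not depend on $\sigma$, and $\hat a=\gamma/\eps$, $\hat b=1/(\eps\gamma)$.

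We magnify the neighborhood of the cone by setting
$$
s=h^2z,\qquad \Pi=hP,\qquad Y=hZ,\qquad \cD=z\frac d{dz}.
$$
Then $J=(h^2P-1)/(\eps h)$, and \eqref{eq:sys} and \eqref{eq:Ydot} become
\begin{equation}\label{eq:inner}
\begin{aligned}
(1-s)\cD S&=-P(\hat a+s\hat b)-\eps^{-1}(1-h^2P)Z,\\
(1-s)\cD P&=-\eps SZ,\\
(1-s)\cD Z&=(1-s)z\hat B-\big(4\eps s+(1+s)^2\big)SP,\\
(1-s)\cD\hat a&=-2h^2sSP,\qquad (1-s)\cD\hat b=-2h^2SP .
\end{aligned}
\end{equation}
We regard $X=(S,P,Z,\hat a,\hat b)$ as five independent unknowns, and we prescribe
\begin{equation}\label{eq:X0}
X(0)=X_0(\sigma,h):=\big(\sigma,0,0,\hat a(\sigma,h),\hat b(\sigma,h)\big).
\end{equation}
This loses nothing.  Indeed, for $h>0$ the difference between $hZ$ and the expression for $Y$ in \eqref{eq:abbr} is constant and vanishes at $z=0$.  So an analytic solution of \eqref{eq:inner}, \eqref{eq:X0} is a solution of \eqref{eq:sys} with values in $\Sigma$.

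The system \eqref{eq:inner} is regular in $h$ at $h=0$.  There $\hat a$, $\hat b$ and $\hat B$ are constant, and
\begin{equation}\label{eq:limit}
\cD S=-\eps^{-1}(\gamma P+Z),\qquad \cD P=-\eps SZ,\qquad \cD Z=\hat Bz-SP .
\end{equation}
Let $c=\gamma\hat B>0$ and $\sigma_*=1/(\eps\gamma)$.  Differentiation shows that solutions with initial value \eqref{eq:X0} satisfy
$$
\tfrac12(S^2-\sigma^2)+\eps^{-1}cz=\eps^{-1}\gamma Z+\eps^{-2}P .
$$
Combining this with \eqref{eq:limit}, we find the scalar equation
\begin{equation}\label{eq:scalar}
\cD^2S=\tfrac\eps2S(S^2-\sigma^2)+cz(S-\sigma_*),
\end{equation}
together with
\begin{equation}\label{eq:PZ}
\frac{1-\eps\gamma^2}{\eps^2}P=\tfrac12(S^2-\sigma^2)+\frac{cz}\eps+\gamma\cD S,\qquad Z=-\eps\cD S-\gamma P .
\end{equation}
The key point is that \eqref{eq:limit} has the explicit analytic solution
\begin{equation}\label{eq:explicit}
S\equiv\sigma=\sigma_*,\qquad P=\frac{\eps c}{1-\eps\gamma^2}\,z,\qquad Z=-\gamma P,
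\end{equation}
for which $S$ and $P$ are positive when $z>0$.

We now construct the analytic solutions near \eqref{eq:explicit}.  Let $\lambda=\sqrt\eps\,\sigma_*$, and define the entire function
$$
\varphi(z)=\sum_{j=0}^\infty\frac{(cz)^j}{\Gamma(j+1-\lambda)\Gamma(j+1+\lambda)} .
$$
Its coefficients are positive for large $j$, so $\varphi$ and $\cD\varphi$ tend to $+\infty$ as $z\to+\infty$.  Let $\cA$ be the Banach algebra of real power series with $\sum|f_j|2^j<\infty$.

\begin{lemma}\label{lem:family}
There is a $C^1$ family of solutions $X(\cdot\,;\eta,h)\in\cA^5$ of \eqref{eq:inner}, \eqref{eq:X0}, with $\sigma=\sigma(\eta,h)$, defined for $(\eta,h)$ near $(0,0)$.  At $(\eta,h)=(0,0)$ it is the solution \eqref{eq:explicit}, and $\partial_\eta S=\varphi$.
\end{lemma}

\begin{proof}
Let $\cA_0\subset\cA$ consist of the series without constant term.  The operator $\cD^{-1}$, which divides the $j$th coefficient by $j$, is compact on $\cA_0$.  Write \eqref{eq:inner} as $\cD X=F(z,X;\sigma,h)$.  Since $X_0$ is an equilibrium at $z=0$, the formula
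$$
\Phi(\sigma,\xi,h)=\xi-\cD^{-1}F\big(z,X_0(\sigma,h)+\xi;\sigma,h\big)
$$
defines a smooth map into $\cA_0^5$, for $\xi\in\cA_0^5$ and $(\sigma,h)$ near $(\sigma_*,0)$.  Its zeros are the solutions we want.  At the zero given by \eqref{eq:explicit}, the derivative in $\xi$ is a compact perturbation of the identity.  So the derivative in $(\sigma,\xi)$ is Fredholm of index one.

An element of its kernel is an analytic solution of the linearization of \eqref{eq:limit}.  Its $\hat a$ and $\hat b$ components vanish, and its $P$ and $Z$ components vanish at $z=0$.  The derivation of \eqref{eq:scalar} and \eqref{eq:PZ} applies to the linearized system.  Hence the element is determined by its $S$ component $f$, and
$$
\cD^2f=\lambda^2\big(f-f(0)\big)+czf,\qquad\text{that is,}\qquad (j^2-\lambda^2)f_j=cf_{j-1},\quad j\geq1 .
$$
The solutions of this recursion are the multiples of $\varphi$.  This is also true when $\lambda$ is an integer, since the recursion then forces $f_j=0$ for $j<\lambda$ and leaves $f_\lambda$ free.  Thus the kernel has dimension at most one.  As the index is one, the kernel has dimension exactly one and the derivative is onto.  The implicit function theorem completes the proof.
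\end{proof}

For $z\geq1$ we continue these solutions by \eqref{eq:inner}, which is regular there as long as $s<1$.  The next lemma gives a condition, checkable at bounded $z$, under which a solution is of type II.

\begin{lemma}\label{lem:typeII}
There is $K=K(\eps)$ such that the following holds for $(\eta,h)$ near $(0,0)$ with $h>0$.  Suppose that the solution in Lemma~\ref{lem:family} lies in $\Omega$ on $(0,s_0]$, and that $\Delta:=b(0)-b$ satisfies
\begin{equation}\label{eq:crit}
\kappa\Delta\geq K\max(1,\kappa^2s)
\end{equation}
at $s=s_0$.  Then it is of type II.
\end{lemma}

\begin{proof}
The numbers $a(0)$, $b(0)$ and $B(0)$ are comparable to $\kappa$.  Consider any $s$, up to and including the first exit from $\Omega$, at which \eqref{eq:crit} holds.  Put $\Delta_1=a(0)-a$.  Since $a'=sb'$ and $b$ decreases, we have
$$
0\leq\Delta_1\leq s\Delta,\qquad s\leq\frac\Delta{K\kappa}\les\frac1K .
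$$
By \eqref{eq:Jab},
$$
\Pi^2=\kappa^2+\eps\big(\eps ab+n^2-\omega(b-a)\big).
$$
This quadratic polynomial in $(a,b)$ vanishes at $(a(0),b(0))$.  So does its derivative in $b$, by \eqref{eq:equil}.  Expanding at that point gives
$$
\Pi^2=\eps\Big(\tfrac14(\Delta+\Delta_1)^2+\eps\Delta\Delta_1-B(0)\Delta_1\Big)=\frac\eps4\Delta^2\big(1+O(K^{-1})\big).
$$
Next we use $\eps^2S^2=\eps^2ab-(\kappa-\Pi)^2$, the third equation in \eqref{eq:equil}, and $0\leq\Pi\leq\kappa$.  They give
\begin{align*}
\eps^2S^2&=\eps^2\sigma^2+\Pi(2\kappa-\Pi)-\eps^2\big(a(0)\Delta+b\Delta_1\big)\\
&\geq\kappa\Delta\Big(\frac{\sqrt\eps}2-\eps\gamma-O(K^{-1}+h)\Big).
\end{align*}
By \eqref{eq:gamma} we have $\eps\gamma<\sqrt\eps/2$.  So for large $K$ and small $h$,
$$
\Pi\approx\Delta,\qquad S^2\gtrsim\kappa\Delta\geq K,\qquad \dot\Delta=2S\Pi\gtrsim\sqrt K\,\Delta .
$$
Increasing $K$, we get $\dot\Delta>\Delta$, while $\dot s\leq s$.  Hence $\Delta$ and $\Delta/s$ increase, and \eqref{eq:crit} persists until the solution leaves $\Omega$.  It must leave, since \eqref{eq:crit} keeps $s$ small.  At the exit $S$ and $\Pi$ are positive, so the solution is of type II.
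\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:smooth}]
For $(\eta,h)$ near $(0,0)$, the functions $S$ and $P/z$ are close in $\cA$ to positive constants.  So for $h>0$ the solution lies in $\Omega$ for $0<z\leq1$.  We apply Proposition~\ref{prop:trap} with $s_0=h^2$.

First let $h=0$.  Choose $z_1>1$ with $\varphi(z_1)>|\varphi(0)|$ and $\cD\varphi(z_1)>0$.  We have $S=\sigma_*+\eta\varphi+o(\eta)$ in $C^1([0,z_1])$, and $\sigma=S(0)$.  Fix $\eta_0>0$ so small that, for $\eta=\pm\eta_0$, both $S$ and $P$ are positive on $(0,z_1]$ and
$$
\pm\big(S(z_1)-\sigma\big)>0,\qquad \pm\big(S(z_1)-\sigma_*\big)>0,\qquad \pm\cD S(z_1)>0 .
$$

Take $\eta=-\eta_0$.  By \eqref{eq:scalar}, $S$ is a decreasing concave function of $\log z$ for $z\geq z_1$, as long as it is positive.  It therefore crosses zero transversally, and $S(z_2)<0$ for some $z_2$.  By continuous dependence, the same holds for small $h>0$.  Moreover $J=(h^2P-1)/(\eps h)<0$ on $[0,z_2]$.  So this solution is of type I.

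Take $\eta=\eta_0$, again with $h=0$ at first.  By \eqref{eq:scalar}, $S$ is an increasing convex function of $\log z$ for $z\geq z_1$.  Because of the cubic term, $S\to+\infty$ at a finite point $z_3$.  By \eqref{eq:PZ}, $P>0$ on $(0,z_3)$ and $Z\to-\infty$ at $z_3$.  Thus
$$
\int_0^z2SP\,\frac{dz'}{z'}=2\big(\hat Bz-Z(z)\big)\longrightarrow+\infty\qquad\text{as }z\uparrow z_3 .
$$
Choose $z_4\in(1,z_3)$ at which this integral exceeds $Kz_4$.  For small $h>0$ the solution lies in $\Omega$ for $0<z\leq z_4$, and the last equation in \eqref{eq:inner} gives
$$
\kappa\Delta=\int_0^{z_4}\frac{2SP}{1-h^2z'}\,\frac{dz'}{z'}>Kz_4\qquad\text{at }z=z_4 .
$$
By Lemma~\ref{lem:typeII} the solution is of type II.

Hence, for each large $\kappa$, some $\eta\in(-\eta_0,\eta_0)$ gives a solution of type III.  This solution is analytic near $s=0$, has $b>0$, and satisfies \eqref{eq:compat}.
\end{proof}

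\section{Solutions near the light cone when $\eps\leq0$}\label{sec:finite}

When $\eps\leq0$ we have $\Pi\geq\kappa$ on $\Omega$, so the equilibria \eqref{eq:equil} are not available.  We shoot along an unstable manifold instead, at the cost of finite regularity.

\begin{prop}\label{prop:finite}
Let $-1<\eps\leq0$, let $k\geq2$ be an integer, and let $\kappa>\max(k,\kappa_0)$.  With $\omega=\frac{11}2\kappa$, there is a solution of \eqref{eq:sys} that satisfies the hypotheses of Lemma~\ref{lem:recon}.
\end{prop}

\begin{proof}
The point $(a,b,S,J)=(2\kappa,8\kappa,0,-4\kappa)$ lies on $\Sigma$, and $b<2\omega$ there.  At this point, for $s=0$,
$$
\Pi=(1-4\eps)\kappa,\qquad Y=(2\eps-\tfrac12)\kappa .
$$
So it is an equilibrium of the autonomous system, and it satisfies \eqref{eq:compat}.  Near it $\Sigma$ is a smooth surface with coordinates $(b,S)$, and its tangent plane is given by $da=0$, $dJ=-\frac14db$.  With $\tilde b=b-8\kappa$, the linearized system on $\R\times\Sigma$ is
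$$
\dot s=s,\qquad \dot{\tilde b}=-2\Pi S,\qquad \dot S=-\tfrac{15}8\kappa\tilde b-(8\kappa\Pi+4\kappa B)s,
$$
where $\Pi$ and $B>0$ are evaluated at the equilibrium.  The eigenvalues are $1$ and $\pm\lambda$, with
$$
\lambda^2=\tfrac{15}4(1-4\eps)\kappa^2>k^2 .
$$
The eigenvector for $1$ has $(s,S)=(1,d)$, where $d=(8\kappa\Pi+4\kappa B)/(\lambda^2-1)>0$.  The eigenvector for $\lambda$ has $(s,S)=(0,1)$.  Thus the local unstable manifold $\cW$ is a smooth surface with coordinates $(s,S)$, and on it
\begin{equation}\label{eq:W}
s\frac{dS}{ds}=\lambda S-(\lambda-1)d\,s+O(s^2+S^2)
\end{equation}
with a smooth right side.

We first check the regularity of the orbits in $\cW\setminus\{s=0\}$.  Since $k<\lambda$, there is a unique polynomial $S_k$ of degree at most $k$, vanishing at zero, that solves \eqref{eq:W} up to $O(s^{k+1})$.  On any orbit, $R=S-S_k$ satisfies
$$
sR'=(\lambda+o(1))R+O(s^{k+1})\qquad\text{as }s\to0 .
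$$
If $0<\delta<\min(1,\lambda-k)$, integrating toward $s=0$ gives $R=O(|s|^{k+\delta})$.  Differentiating the equation repeatedly gives $R^{(j)}=O(|s|^{k+\delta-j})$ for $j\leq k$.  So any orbit in $\cW\cap\{s>0\}$, joined to any orbit in $\cW\cap\{s<0\}$, is a $C^k$ solution across $s=0$.

For small $\delta_1>0$, consider the segment $\{s+S=\delta_1,\ s>0,\ S>0\}$ in $\cW$.  Its points are data in $\Omega$, and it suffices to show that one of them is of type III.  At the endpoint $(s,S)=(\delta_1,0)$ we have $\dot S<0$ by \eqref{eq:W}.  So the nearby points are of type I.

The orbit through the other endpoint $(0,\delta_1)$ stays in $s=0$.  On it $a=2\kappa$, and $b$ decreases from $8\kappa$ as long as the orbit is in $\Omega$.  At a point with $a=2\kappa$, $b=2\kappa v^2$, $S=0$ and $J=-2\kappa v\leq0$, we have
$$
E=-\kappa^2(v-2)^2(v+1)(v+3),
$$
which vanishes only for $b=8\kappa$.  By compactness, $S$ is bounded below on the forward orbit while it is in $\Omega$.  Since $\dot b=-2S\Pi$, the orbit leaves $\Omega$, and it does so through $J=0$.  This exit is transversal, as noted in the proof of Proposition~\ref{prop:trap}.  So the nearby points of the segment are of type II, and Proposition~\ref{prop:trap} provides a point of type III.
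\end{proof}

\section{Blow-up for the free equation}\label{sec:free}

\begin{proof}[Proof of Theorems~\ref{thm:main} and \ref{thm:Ck}]
Part i) follows from Lemma~\ref{lem:recon} together with Proposition~\ref{prop:smooth} or Proposition~\ref{prop:finite}.

For part ii), let $\chi$ be a smooth cut-off that equals $1$ for $|x|\leq1$ and $0$ for $|x|\geq2$.  Let $\chi_1$ be smooth, equal to $0$ for $|x|\leq\frac14$ and to $1$ for $|x|\geq\frac12$.  For $0<T\leq\frac18$, put $\psi_0=\chi\psi_*(-T)$.  The functions $\chi_1\psi_0$ are bounded in every Sobolev space, uniformly in $T$, because $\psi_*$ is smooth on $[-\frac18,0]\times\{\frac14\leq|x|\leq2\}$.  So if $T$ is small, the solution $\tilde\psi$ with $\tilde\psi(-T)=\chi_1\psi_0$ is smooth on $[-T,0]\times\R^2$.  By finite speed of propagation it has compact support, and it equals $\psi_*$ for $\frac58<|x|<\frac78$.

Define $\psi=\psi_*$ for $|x|\leq\frac34$ and $\psi=\tilde\psi$ for $|x|\geq\frac34$.  This is the solution with data $\psi_0$.  The supremum norm is given by \eqref{eq:ss}, since $\Psi$ is bounded and nonzero.  The growth of the $L^4$ norm follows from $|y|\,|\Psi(y)|^2\to c^2>0$ as $|y|\to\infty$.
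\end{proof}

\section{Blow-up in the presence of a potential}\label{sec:pot}

Let $\eps>0$, let $\Psi$ and $\omega$ be as in Theorem~\ref{thm:main}, and let $\B$ be the unit disc.  Note that $\Psi$ does not vanish identically on $\B$, since $b(0)>0$.  In the cone $|x|\leq-t$ we write
$$
\psi(t,x)=|t|^{-\frac12-i\omega}\big(\Psi(y)+v(\tau,y)\big),\qquad \tau=-\log|t|,\quad y=x/|t| .
$$
By \eqref{eq:profile}, equation \eqref{eq:NLD} becomes
\begin{equation}\label{eq:v}
\partial_\tau v=Lv+G(\tau,v),\qquad L=-(y+\alpha)\cdot\nabla+\Lambda(y).
\end{equation}
Here $\Lambda$ is a smooth, real-linear multiplication operator.  The function $G$ is the sum of $-ie^{-\tau}V(e^{-\tau}y)(\Psi+v)$ and the terms of $iN(\Psi+v)(\Psi+v)$ that are quadratic or cubic in $v$.  Write $\|\cdot\|_k$ for the norm of $H^k(\B)$.  For $k\geq2$, $\tau\geq0$, and $v,w$ in the unit ball, we have
\begin{equation}\label{eq:G}
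\begin{aligned}
\|G(\tau,0)\|_k&\les e^{-\tau},\\
\|G(\tau,v)-G(\tau,w)\|_k&\les\big(e^{-\tau}+\|v\|_k+\|w\|_k\big)\|v-w\|_k .
\end{aligned}
\end{equation}

\begin{prop}\label{prop:stab}
There are $k\geq2$, $\nu>0$ and a finite dimensional real subspace $\mathcal F\subset C^\infty(\overline\B)$ with the following property.  If $\tau_0$ is large and $\|f\|_k$ is small, then for some $f_1\in\mathcal F$ the solution of \eqref{eq:v} with $v(\tau_0)=f+f_1$ exists for all $\tau\geq\tau_0$ and satisfies
$$
\|v(\tau)\|_k\les\big(\|f\|_k+e^{-\tau_0}\big)e^{-\nu(\tau-\tau_0)} .
$$
\end{prop}

\begin{proof}
The operator $-(y+\alpha)\cdot\nabla$, with no boundary condition, generates on each $H^k(\B)$ the semigroup
$$
f\longmapsto\big(e^{-i(1-e^{-\tau})D_0}\tilde f\,\big)(e^{-\tau}y).
$$
Here $\tilde f$ is any extension of $f$, and the choice is irrelevant by finite speed of propagation.  Since $\Lambda$ is a bounded perturbation, $L$ generates a semigroup on each $H^k(\B)$ as well.

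Let $f$ be smooth, let $v=e^{\tau L}f$, and let $w$ be a derivative of $v$ of order $k$.  The matrix $1+\alpha\cdot y$ is nonnegative on $\partial\B$, so the boundary term in the integration by parts has a favorable sign.  Commuting $k$ derivatives with $y\cdot\nabla$ produces $kw$.  Therefore
$$
\frac12\frac d{d\tau}\|w\|_0^2\leq\big(1-k+\|\Lambda\|_\infty\big)\|w\|_0^2+C_k\|v\|_{k-1}\|w\|_0 .
$$
Fix $k\geq\|\Lambda\|_\infty+3$.  Using also the semigroup bound on $H^{k-1}$, we obtain
$$
\|e^{\tau L}f\|_k\leq e^{-2\tau}\|f\|_k+Ce^{C\tau}\|f\|_{k-1}.
$$

We recall Hennion's theorem \cite{Hen}.  Let $U$ be a bounded operator on a Banach space whose unit ball is totally bounded in a weaker norm $|\cdot|$.  If $\|U^jf\|\leq\rho^j\|f\|+C_j|f|$ for all $j$, then the spectrum of $U$ outside the closed disc of radius $\rho$ consists of isolated eigenvalues of finite multiplicity.  We apply this to the complexification of $e^L$, with $\rho=e^{-2}$.  Choose $\nu\in(0,1)$ so that the circle of radius $e^{-\nu}$ misses the spectrum.  Let $Q$ be the Riesz projection onto the part of the spectrum outside this circle.  It is real, has finite rank, and commutes with the semigroup.  For some $\delta>0$ and all $\tau\geq0$,
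\begin{equation}\label{eq:dich}
\|e^{\tau L}(1-Q)\|\les e^{-(\nu+\delta)\tau},\qquad \|e^{-\tau L}Q\|\les e^{(\nu-\delta)\tau}.
\end{equation}
Smooth functions are dense, so $Q$ maps them onto its range.  Hence there is a linear map $I:\operatorname{Ran}Q\to C^\infty(\overline\B)$ with $QI=\mathrm{id}$.  Let $\mathcal F$ be the range of $I$.

Given a function $v$, define
$$
f_1=-I\Big(Qf+\int_{\tau_0}^\infty e^{(\tau_0-\tau')L}QG(\tau',v)\,d\tau'\Big),
$$
and consider the equation
\begin{multline*}
v(\tau)=e^{(\tau-\tau_0)L}(1-Q)(f+f_1)+\int_{\tau_0}^\tau e^{(\tau-\tau')L}(1-Q)G(\tau',v)\,d\tau'\\
-\int_\tau^\infty e^{(\tau-\tau')L}QG(\tau',v)\,d\tau' .
\end{multline*}
We use the norm $\sup_{\tau\geq\tau_0}e^{\nu(\tau-\tau_0)}\|v(\tau)\|_k$.  By \eqref{eq:G} and \eqref{eq:dich}, the right side is a contraction on the ball of radius $C(\|f\|_k+e^{-\tau_0})$, if $C$ is large and this radius is small.  The fixed point solves \eqref{eq:v} in the Duhamel sense, and $v(\tau_0)=f+f_1$ by the definition of $f_1$.
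\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pot}]
Apply Proposition~\ref{prop:stab} with $f=0$, and put $t_0=-e^{-\tau_0}$.  Since $f_1$ is smooth, the corresponding function $\psi(t_0,\cdot)$ is smooth on the closed disc $|x|\leq|t_0|$.  Extend it to a function in $C_c^\infty(\R^2)$.  Suppose that the solution of \eqref{eq:NLD} with these data exists on $[t_0,0]$.  Its restriction to the cone solves \eqref{eq:v}, so by uniqueness it is given there by the function $v$ of Proposition~\ref{prop:stab}.  Since $v(\tau)\to0$ uniformly, $\|\psi(t)\|_\infty\gtrsim|t|^{-\frac12}$ as $t\uparrow0$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:3d}]
In the standard representation, spinors of the form $(\psi_1,0,0,\psi_2)$ that do not depend on $x_3$ are preserved by the equation.  On them it reduces to \eqref{eq:NLD} with $V=m\beta$, $g_1=c_0+c_1$ and $g_2=c_0-c_1$, so that $|g_2|<|g_1|$.  Take data from Theorem~\ref{thm:pot}, with lifespan $T$, and multiply them by a cut-off in $x_3$ that equals $1$ for $|x_3|\leq T+1$.  By finite speed of propagation, the resulting solution agrees with the two dimensional one on $|x_3|\leq1$ as long as both exist.  So its lifespan is at most $T$.
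\end{proof}

\section{The Lorentz invariant case}\label{sec:soler}

The first integral $E$ also explains why the construction stops at $g_2=-g_1$.

\begin{prop}\label{prop:soler}
Let $V=0$ and $g_2=-g_1$.  Let $\psi_*$ be a solution in the cone $|x|\leq-t$ that has both the forms \eqref{eq:ss} and \eqref{eq:ansatz}, for some $\omega\in\R$ and $\ell\in\Z$.  If $\Psi\in C^1(\overline\B)$, then $\Psi=0$.
\end{prop}

\begin{proof}
We may assume that $N(\psi)=(\psi^*\beta\psi)\beta$.  The computations of Section~\ref{sec:red} apply with $\eps=1$ and with the terms containing $n$ deleted.  In particular $(a-sb)'=-b$, and
$$
E=2\kappa J-S^2+\omega(b-a)
$$
is constant.  Since $\Psi$ is bounded, $a$ and $b$ tend to zero as $s\to1$.  Hence $E=0$ and $a(0)=\int_0^1b\,ds$.  It therefore suffices to show that $a(0)=0$.

At $s=0$, the second equation in \eqref{eq:pq} reads $(-\kappa+iS)p=i\omega q$.  Multiplying by $\overline p$ gives
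$$
\omega J=-\kappa a,\qquad S(a-\omega)=0 .
$$
Suppose that $a>0$ at $s=0$.  Then $\omega\neq0$.  If $S=0$, then $b=\kappa^2a/\omega^2$ and $E=-a(\kappa^2+\omega^2)/\omega$.  If $a=\omega$, then $J=-\kappa$, $S^2=ab-\kappa^2$ and $E=-\kappa^2-a^2$.  Both cases contradict $E=0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ANZ} M.~J. Ablowitz, S.~D. Nixon and Y. Zhu, \emph{Conical diffraction in honeycomb lattices}, Phys. Rev. A 79 (2009), 053830.

\bibitem{AS} J. Arbunich and C. Sparber, \emph{Rigorous derivation of nonlinear Dirac equations for wave propagation in honeycomb structures}, J. Math. Phys. 59 (2018), 011509.

\bibitem{BH} I. Bejenaru and S. Herr, \emph{The cubic Dirac equation: small initial data in $H^{1/2}(\R^2)$}, Comm. Math. Phys. 343 (2016), 515--562.

\bibitem{Bor} W. Borrelli, \emph{Weakly localized states for nonlinear Dirac equations}, Calc. Var. Partial Differential Equations 57 (2018), no.~155.

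\bibitem{BC} N. Bournaveas and T. Candy, \emph{Global well-posedness for the massless cubic Dirac equation}, Int. Math. Res. Not. (2016), 6735--6828.

\bibitem{BCG} T. Buckmaster, G. Cao-Labora and J. G\'omez-Serrano, \emph{Smooth imploding solutions for 3D compressible fluids}, Forum Math. Pi 13 (2025).

\bibitem{Can} T. Candy, \emph{Global existence for an $L^2$ critical nonlinear Dirac equation in one dimension}, Adv. Differential Equations 16 (2011), 643--666.

\bibitem{CH} T. Candy and S. Herr, \emph{On the Majorana condition for nonlinear Dirac systems}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 35 (2018), 1707--1717.

\bibitem{CHN} T. Candy, S. Herr and K. Nakanishi, \emph{Global existence and scattering of large solutions of the cubic Dirac equation}, arXiv:2611.27672.

\bibitem{DO} P. D'Ancona and M. Okamoto, \emph{Blowup and ill-posedness results for a Dirac equation without gauge invariance}, Evol. Equ. Control Theory 5 (2016), 225--234.

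\bibitem{Don} R. Donninger, \emph{On stable self-similar blowup for equivariant wave maps}, Comm. Pure Appl. Math. 64 (2011), 1095--1147.

\bibitem{EGG} M.~B. Erdo\u gan, M. Goldberg and W.~R. Green, \emph{The massless Dirac equation in two dimensions: zero-energy obstructions and dispersive estimates}, J. Spectr. Theory 11 (2021), 935--979.

\bibitem{EV} M. Escobedo and L. Vega, \emph{A semilinear Dirac equation in $H^s(\R^3)$ for $s>1$}, SIAM J. Math. Anal. 28 (1997), 338--362.

\bibitem{FW} C.~L. Fefferman and M.~I. Weinstein, \emph{Waves in honeycomb structures}, Journ\'ees \'Equations aux D\'eriv\'ees Partielles (2012).

\bibitem{FL} J. Fr\"ohlich and E. Lenzmann, \emph{Blowup for nonlinear wave equations describing boson stars}, Comm. Pure Appl. Math. 60 (2007), 1691--1705.

\bibitem{HC} L.~H. Haddad and L.~D. Carr, \emph{The nonlinear Dirac equation in Bose--Einstein condensates: foundation and symmetries}, Phys. D 238 (2009), 1413--1421.

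\bibitem{Har} P. Hartman, \emph{Ordinary Differential Equations}, 2nd ed., SIAM, Philadelphia, 2002.

\bibitem{Hen} H. Hennion, \emph{Sur un th\'eor\`eme spectral et son application aux noyaux lipchitziens}, Proc. Amer. Math. Soc. 118 (1993), 627--634.

\bibitem{HP} H. Huh and D.~E. Pelinovsky, \emph{Nonexistence of self-similar blowup for the nonlinear Dirac equations in $(1+1)$ dimensions}, Appl. Math. Lett. 92 (2019), 176--183.

\bibitem{MRRS} F. Merle, P. Rapha\"el, I. Rodnianski and J. Szeftel, \emph{On the implosion of a compressible fluid I, II}, Ann. of Math. 196 (2022), 567--778 and 779--889.

\bibitem{Sh} J. Shatah, \emph{Weak solutions and development of singularities of the $SU(2)$ $\sigma$-model}, Comm. Pure Appl. Math. 41 (1988), 459--469.

\end{thebibliography}

\end{document}
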